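\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Stabilization of gravity water waves]{Global solutions and stabilization for gravity water waves with a localized absorbing beach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the periodic water-wave equations without surface tension, damped by a pressure feedback on an arbitrary open part of the surface. When the pressure is proportional to the velocity potential, small waves exist globally and return to rest, in every dimension and depth. The polynomial decay rate we obtain is optimal under the geometric control condition. Global existence and decay also hold for Alazard's flux feedback. In contrast, when the pressure is proportional to the time derivative of the elevation, the Cauchy problem is ill-posed.
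\end{abstract}

\maketitle

\section{Introduction}

The gravity water-wave equations, in the formulation of Zakharov and Craig--Sulem (see \cite{Lbook}), are
\begin{equation}\label{WW}
\begin{cases}
\partial_t\eta=G(\eta)\psi,\\[2pt]
\partial_t\psi+\eta+\dfrac12|\nabla\psi|^2-\dfrac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=-P.
\end{cases}
\end{equation}
They describe an irrotational perfect fluid filling $\{x\in\T^d,\ -b<y<\eta(t,x)\}$, where $d\geq1$ and $0<b\leq\infty$. Gravity is normalized to $1$ and there is no surface tension. The function $\psi$ is the trace of the velocity potential $\phi$ on the surface, $G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla\phi)|_{y=\eta}$ is the Dirichlet--Neumann operator, and $P$ is an exterior pressure. The mean of $\eta$ is conserved, and we take it to be zero.

For $P=0$, local well-posedness is well understood, after the works of Wu \cite{Wu}, Lannes \cite{L05} and Alazard, Burq and Zuily \cite{ABZ}. Periodic waves do not decay, and for general small periodic data we know only of long but finite lifespans, as in \cite{BFP}.

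We address the problem of stabilization. In a numerical wave tank, waves are removed by an \emph{absorbing beach}. One fixes
$$\chi\in C^\infty(\T^d),\qquad \chi\geq0,\qquad \chi\not\equiv0,$$
and prescribes $P$ by a feedback acting in $\{\chi>0\}$. We consider three laws:
\begin{align}
P&=\chi\psi,\label{law1}\\
\partial_xP&=\chi\int_{-b}^{\eta}\partial_x\phi\,dy\qquad(d=1),\label{law2}\\
P&=\chi\partial_t\eta.\label{law3}
\end{align}
The first and the third come from the numerical literature (see \cite{CBS,Cl}), and the second is the one studied by Alazard \cite{A18}. The question is the following: given a small initial wave, does the closed-loop system have a global solution, does this solution return to rest, and at which rate?

With surface tension, short waves travel fast and much is known. Local exact controllability was proved by Alazard, Baldi and Han-Kwan \cite{ABH}, and extended by Zhu \cite{Zhu} and by Haus and Pasquali \cite{HP}. Stabilization was studied by Alazard \cite{A17}, with the law \eqref{law3}, and by Ding and Zhao \cite{DZ}. Without surface tension, short waves are slow. For linearized models, polynomial decay was obtained by Su, Tucsnak and Weiss \cite{STW} and by Alazard, Marzuola and Wang \cite{AMW}. For the nonlinear equations, Alazard \cite{A18} proved energy decay estimates under \eqref{law2}, for solutions which are assumed to exist and to obey a priori bounds on the time interval considered. To our knowledge, global existence and convergence to rest for general small data were not known for any of the three laws.

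We write $u=(\eta,\psi)$. We denote by $|u|_s$ the norm of $H^s\times H^s$ and by $\|u\|_s$ the norm of $X^s=H^s\times H^{s+1/2}$. The subspace of $X^s$ where $\int\eta=0$ is $X_0^s$. Set
$$
\gamma=\begin{cases}2&\text{if every straight line of $\T^d$ meets $\{\chi>0\}$},\\ 1/3&\text{otherwise.}\end{cases}
$$
The first case is the geometric control condition. It always holds when $d=1$.

Our first result concerns the linearization of \eqref{WW}, \eqref{law1} at rest:
\begin{equation}\label{lin}
\partial_tu=Au,\qquad A(\eta,\psi)=(G_0\psi,\,-\eta-\chi\psi),\qquad G_0=|D|\tanh(b|D|).
\end{equation}

\begin{theorem}\label{thmlin}
If $0\leq\sigma\leq s$ belong to $\frac12\Z$, then for $u_0\in X_0^s$ and $t\geq0$,
$$\|e^{tA}u_0\|_\sigma\leq C(1+t)^{-\gamma(s-\sigma)}\|u_0\|_s.$$
\end{theorem}

This statement is of a known type, and for $d=1$ it is essentially contained in \cite{AMW}. Our main result is its nonlinear counterpart. The vertical and horizontal velocities at the surface are
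$$B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta.$$
As in \cite{Lbook}, we measure the solution by
$$\E_N(u)=|u|_N+\sum_{|\alpha|=N}\|\partial^\alpha\psi-B\partial^\alpha\eta\|_{H^{1/2}}.$$
For small $u$ one has $\E_N(u)\leq C|u|_{N+1/2}$. Throughout the paper, $N\geq4d+22$ is an integer, and a \emph{solution} is continuous in time with values in $H^{N-1}\times H^{N-1}$ and locally bounded in $H^N\times H^N$.

\begin{theorem}\label{main}
There exist $\varepsilon_0,C>0$ with the following property. If $\int\eta_0=0$ and $\E_N(u_0)\leq\varepsilon_0$, then \eqref{WW}, \eqref{law1} has a unique solution on $[0,\infty)$ with $u(0)=u_0$, and
\begin{equation}\label{mainest}
\E_N(u(t))\leq C\E_N(u_0),\qquad \|u(t)\|_0\leq C(1+t)^{-\gamma N}\E_N(u_0).
\end{equation}
\end{theorem}

\begin{remark}
By interpolation, $|u(t)|_\sigma=O(t^{-\gamma(N-\sigma)})$ for $0\leq\sigma\leq N$. If $\chi$ and $u_0$ are even in each variable, then so is the solution. This covers the rectangular tank $(0,\pi)^d$ with vertical walls.
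\end{remark}

The law \eqref{law2} is posed in such a tank. There the flux $\int\partial_x\phi\,dy$ equals $-\partial_x^{-1}\partial_t\eta$, where $\partial_x^{-1}$ is taken to vanish on constants. A pressure which is constant in $x$ does not affect the flow. Hence, with $\Pi\psi$ denoting the mean of $\psi$, we may write \eqref{law2} as
\begin{equation}\label{law2bis}
P=\mathcal K\partial_t\eta+\Pi\psi,\qquad \mathcal K=-\partial_x^{-1}\chi\,\partial_x^{-1}.
\end{equation}

\begin{theorem}\label{flux}
Let $d=1$. Theorem \ref{main} holds for \eqref{WW}, \eqref{law2bis}, with $\gamma$ replaced by $1$.
\end{theorem}

In the opposite direction, we have two negative results. The first shows that the exponent $\gamma=2$ is optimal, and that the rate does deteriorate when a closed geodesic avoids the beach.

\begin{theorem}\label{sharp}
Suppose that $\|u(t)\|_0\leq f(t)\E_N(u_0)$ for all the solutions given by Theorem \ref{main}. If $\supp\chi\neq\T^d$, then $f(t)\geq c(1+t)^{-2N}$ for some $c>0$. If a closed geodesic does not meet $\supp\chi$, then $f(t)\geq c(1+t)^{-2N/3}$.
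\end{theorem}

The second concerns \eqref{law3}. This law dissipates the physical energy, but it does not define an evolution.

\begin{theorem}\label{ill}
For every $\varepsilon>0$ there exists $\psi_0$ with $\|\psi_0\|_{H^{N+1/2}}\leq\varepsilon$ such that \eqref{WW}, \eqref{law3} has no solution with $u(0)=(0,\psi_0)$ on any interval $[0,T]$, $T>0$.
\end{theorem}

Our linear analysis has parallels with the method used by Rivas and Sun \cite{RS} for the KP-II equation, which goes back to Lebeau \cite{Leb}. There, each frequency is observed on its own time scale, by averaging along rays and applying the sharp G\aa rding inequality, and slow wave packets provide the obstructions. A gravity wave of frequency $k$ needs a time $k^{1/2}$ to reach the beach, and a time $k^{3/2}$ if it can do so only by transverse dispersion. These scales grow with $k$, so uniform decay fails. But they grow only polynomially, so decay can be bought with derivatives.

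To use this in a quasilinear system, we combine the decay of a low norm with a bound for a high norm. This scheme is classical; see \cite{GT} for viscous surface waves. The difficulty here is that derivatives do not commute with $\chi$, which produces linear errors in the high-order estimate. We remove them by applying a power of the damped generator $A$ to a good unknown. We have not optimized $N$, and we do not claim that $\gamma=1/3$ is optimal.

Section 2 collects the preliminary estimates. Section 3 proves Theorem \ref{thmlin}, and Section 4 proves Theorems \ref{main} and \ref{flux}. The two negative results are proved in Section 5.

\section{Notations and Preliminaries}

We take $\T^d=\R^d/(2\pi\Z)^d$ and write $\langle t\rangle=1+|t|$. The scalar product of $L^2$ is $(\cdot,\cdot)$, and $\Psi^p$ is the usual class of pseudo-differential operators of order $p$. The notation $X\lesssim Y$ means $X\leq CY$, where $C$ may depend on $d,b,\chi,N$. We set
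$$r=d+4,\qquad m=2r,\qquad\text{so that }N\geq2m+6.$$
We use the following two results.

\begin{proposition}[\cite{BT}]\label{BT}
Let $A$ generate a bounded semigroup on a Hilbert space. Suppose that $i\R$ lies in the resolvent set, and that $\|(i\lambda-A)^{-1}\|=O(|\lambda|^\alpha)$ as $|\lambda|\to\infty$, with $\alpha>0$. Then $\|e^{tA}A^{-1}\|=O(t^{-1/\alpha})$ as $t\to\infty$.
\end{proposition}

\begin{proposition}[Jaffard, Komornik; see \cite{AM}]\label{Jaf}
For every non-empty open set $\omega\subset\T^d$ there is $C$ such that $\|w\|_{L^2}^2\leq C\int_0^1\|e^{it\Delta}w\|_{L^2(\omega)}^2dt$ for all $w\in L^2(\T^d)$.
\end{proposition}

We also need a standard commutator bound. If $Y\in\Psi^p$, $|p|\leq1$ and $|\sigma|\leq2$, then
\begin{equation}\label{comm}
\|[Y,f]w\|_{H^\sigma}\lesssim\|f\|_{H^{d+5}}\|w\|_{H^{\sigma+p-1}},
\end{equation}
uniformly for $Y$ in bounded sets. Indeed, if $q$ is the symbol of $Y$, then $e^{-il\cdot x}[Y,e^{il\cdot x}]$ has the symbol $q(x,\xi+l)-q(x,\xi)$. This is $O(\langle l\rangle^3\langle\xi\rangle^{p-1})$ together with its $x$-derivatives. Thus $[Y,e^{il\cdot x}]$ has norm $O(\langle l\rangle^5)$ between the spaces in \eqref{comm}, and we sum the Fourier series of $f$.

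The next lemma contains classical facts (see \cite{Lbook}). We include a proof which covers the torus and all depths.

\begin{lemma}\label{DN}
Let $r\leq s\leq m$ be an integer and $0\leq\sigma\leq s-\frac12$. Near $0\in H^s$, the map $\eta\mapsto G(\eta)\in\mathcal L(H^\sigma,H^{\sigma-1})$ is analytic. The operator $G(\eta)$ is symmetric and $G(\eta)1=0$. If $\eta$ is small in $H^m$, $q(D)\in\Psi^0$ is a Fourier multiplier, and $v$, $U$ are real, then
\begin{align}
\|[q(D),G(\eta)]U\|_{H^{1/2}}&\lesssim\|\eta\|_{H^m}\|U\|_{H^{1/2}},\label{DNcomm}\\
|(G(\eta)U,v\cdot\nabla U)|&\lesssim\|v\|_{C^1}\|U\|_{H^{1/2}}^2.\label{Rel}
\end{align}
\end{lemma}

\begin{proof}
Flatten the domain by $y=y'+\rho(y')\eta(x)$, where $\rho=1+y'/b$, or $\rho=1$ if $b=\infty$. Let $\overline\nabla=\nabla_{x,y'}$. The Dirichlet form becomes $\iint(I+Q)\overline\nabla\Phi\cdot\overline\nabla\Phi'$. Here $Q$ is a symmetric matrix, polynomial in $\rho\in[0,1]$, whose coefficients are analytic functions of $(\eta,\nabla\eta)$ vanishing at $0$. Multiplication by $Q$ is bounded and small on $\mathcal H^\tau=L^2_{y'}H_x^\tau$ for $0\leq\tau\leq s-1$.

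Let $JU$ be the gradient of the flat harmonic extension of $U$. Then $J:H^{\tau+1/2}\to\mathcal H^\tau$ and $J^*:\mathcal H^\tau\to H^{\tau-1/2}$. Let $\mathcal P$ be the orthogonal projection of $\mathcal H^0$ onto the gradients of functions vanishing at $y'=0$. Both $J$ and $\mathcal P$ commute with Fourier multipliers in $x$.

The potential $\Phi$ with trace $U$ satisfies $\overline\nabla\Phi-JU=\mathcal P\overline\nabla\Phi=-\mathcal PQ\overline\nabla\Phi$. Therefore
$$G(\eta)=J^*(I+Q)(I+\mathcal PQ)^{-1}J.$$
A Neumann series gives analyticity for $\sigma\geq\frac12$. Symmetry follows from the Dirichlet form, and gives the range $0\leq\sigma\leq\frac12$ by duality. By \eqref{comm}, $[q(D),Q]$ maps $\mathcal H^0$ to $\mathcal H^1$ with norm $O(\|\eta\|_{H^m})$, and \eqref{DNcomm} follows from the formula above. Finally,
\begin{align*}
(G(\eta)U,v\cdot\nabla U)&=\iint(I+Q)\overline\nabla\Phi\cdot\overline\nabla(v\cdot\nabla\Phi)\\
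&=\sum_j\iint\Big((I+Q)\overline\nabla\Phi\cdot\overline\nabla v_j\,\partial_j\Phi-\tfrac12\partial_j\big(v_j(I+Q)\big)\overline\nabla\Phi\cdot\overline\nabla\Phi\Big),
\end{align*}
which gives \eqref{Rel}.
\end{proof}

Write \eqref{WW} as $\partial_tu=F(u)-(0,P)$, and abbreviate $G=G(\eta)$. Lannes' shape derivative formula \cite{L05,Lbook} states that $dG(\eta)[\zeta]\psi=-G(B\zeta)-\dv(V\zeta)$. For $v=(\zeta,\varphi)$ it gives
\begin{equation}\label{dF}
\begin{split}
dF_1(u)v&=G(\varphi-B\zeta)-\dv(V\zeta),\\
dF_2(u)v-B\,dF_1(u)v&=-\zeta-V\cdot(\nabla\varphi-B\nabla\zeta).
\end{split}
\end{equation}
We put $A_0=dF(0)$, so that $A_0(\eta,\psi)=(G_0\psi,-\eta)$.

By Lemma \ref{DN}, \eqref{dF} and the embedding $H^{r-2}\subset C^2$, there is $\delta_0\in(0,1)$, independent of $N$, such that the following maps are smooth with bounded derivatives of every order:
\begin{itemize}
\item $u\mapsto B,V,F(u)$, from $\{|u|_s\leq\delta_0\}$ to $H^{s-2}$, for integers $r\leq s\leq m$;
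\item $u\mapsto dF(u)$, from $\{|u|_r\leq\delta_0\}$ to $\mathcal L(H^{\tau+1},H^\tau)$, for $\tau\in\{-1,0,1\}$.
\end{itemize}
Let $\partial$ be one of $\partial_1,\dots,\partial_d$. Since $F$ commutes with translations, the Fa\`a di Bruno formula gives
\begin{equation}\label{Faa}
\partial^nF(u)=dF(u)\partial^nu+\sum c_l\,d^jF(u)[\partial^{l_1}u,\dots,\partial^{l_j}u].
\end{equation}
The sum runs over $j\geq2$ and $l_1\geq\dots\geq l_j\geq1$ with $l_1+\dots+l_j=n$.

\begin{lemma}\label{tame}
Let $|u|_m\leq\delta_0$, $n\leq N$ and $\tau\in\{0,1\}$. A term of the sum in \eqref{Faa} with $l_1+\tau<N$ is bounded in $H^\tau\times H^\tau$ by $C|u|_m|u|_N$. Moreover, $F$ is locally Lipschitz from $H^N\cap\{|u|_m\leq\delta_0\}$ to $H^{N-1}$, and
\begin{equation}\label{quad}
|F(u)-A_0u|_{N-1}\lesssim|u|_m|u|_N,\qquad |F(u)-A_0u|_1\lesssim|u|_m^2.
\end{equation}
\end{lemma}

\begin{proof}
The term is bounded by $C\prod_i|u|_{n_i}$, where $n_1=l_1+\tau+1$ and $n_i=l_i+r$ for $i\geq2$. All $n_i$ are at most $N$, since $l_i\leq N/2$ for $i\geq2$. We claim that $\sum_i(n_i-m)_+\leq N-m$. This is clear if at most one $n_i$ exceeds $m$. Otherwise we use $n_i-m\leq l_i-r$, and the sum is at most $N-2r=N-m$. Interpolation between $H^m$ and $H^N$ now bounds the product by $|u|_m^{j-1}|u|_N$.

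The Lipschitz property and the first bound in \eqref{quad} follow from \eqref{Faa} with $n=N-1$ and $\tau=0$, because $dF(u)-A_0=O(|u|_r)$ in $\mathcal L(H^1,L^2)$. The second bound is Taylor's formula.
\end{proof}

\section{Decay of the linearized equation}

\subsection{Reduction to a stationary estimate}

For $z=(\zeta,U)\in X_0^0$, define
$$e(z,z)=\|\zeta+\chi U\|_{L^2}^2+(G_0U,U).$$
This is equivalent to $\|z\|_0^2$. Indeed, the second term controls $U-\Pi U$, and then $\int(\zeta+\chi U)=\int\chi U$ controls $\Pi U$. A direct calculation gives
\begin{equation}\label{diss}
\re e(Az,z)=-\|\sqrt\chi\,(\zeta+\chi U)\|_{L^2}^2\leq0.
\end{equation}
Also, $A:X_0^{s+1/2}\to X_0^s$ is an isomorphism for $s\geq0$. In the equation $Az=f$, the first component determines $U$ up to a constant, the second gives $\zeta$, and the condition $\int\zeta=0$ fixes the constant.

Hence $A$ generates a bounded semigroup on $X_0^0$, its resolvent is compact, and
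\begin{equation}\label{iso}
\|A^nz\|_0\sim\|z\|_{n/2},\qquad z\in X_0^{n/2}.
\end{equation}
Let $L(\lambda)=G_0-\lambda^2+i\lambda\chi$. We reduce Theorem \ref{thmlin} to the following estimate.

\begin{proposition}\label{stat}
The operator $L(\lambda)$ is injective for real $\lambda\neq0$. For large real $\lambda$,
\begin{equation}\label{statest}
\|w\|_{L^2}\lesssim|\lambda|^{2/\gamma-1}\|L(\lambda)w\|_{L^2},\qquad w\in H^1.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmlin}]
The equation $(i\lambda-A)z=f$ is equivalent to
$$\zeta=f_2-(i\lambda+\chi)U,\qquad L(\lambda)U=i\lambda f_2-f_1.$$
In particular $A$ has no spectrum on $i\R$. For $|\lambda|$ large, split $f_2=f'+f''$, where $f'$ contains the frequencies $|\xi|\leq\lambda^2$. Then $w=U-f'/(i\lambda)$ satisfies
$$L(\lambda)w=i\lambda f''-f_1-\chi f'-G_0f'/(i\lambda),$$
and the right side is $O(\|f\|_0)$ in $L^2$. Pairing with $w$ gives
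$$(G_0w,w)\lesssim\lambda^2\|w\|_{L^2}^2+\|f\|_0\|w\|_{L^2}.$$
With \eqref{statest}, we obtain $\|z\|_0\lesssim|\lambda|^{2/\gamma}\|f\|_0$. By Proposition \ref{BT},
$$\|e^{tA}A^{-n}\|\leq\|e^{tA/n}A^{-1}\|^n\lesssim\langle t\rangle^{-n\gamma/2}.$$
The theorem follows from \eqref{iso}.
\end{proof}

\subsection{Propagation estimate}

\begin{proof}[Proof of Proposition \ref{stat}]
In this proof, a norm without index is the $L^2$ norm. Let $f=L(\lambda)w$. The imaginary part of $(f,w)$ gives
\begin{equation}\label{imag}
|\lambda|\,\|\sqrt\chi\,w\|^2\leq\|f\|\|w\|.
\end{equation}
If $f=0$ and $\lambda\neq0$, then $\chi w=0$ and $G_0w=\lambda^2w$. So $w$ is a trigonometric polynomial which vanishes on an open set, and $w=0$. From now on $|\lambda|$ is large.

\medskip
\emph{\textbf{Case 1}: every line meets $\{\chi>0\}$.} By compactness, there are $T_0,c_0>0$ such that
$$\overline\chi(x,\xi):=\frac1{T_0}\int_0^{T_0}\chi\Big(x+\tau\frac{\xi}{|\xi|}\Big)d\tau\geq c_0.$$
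Let $\Theta\in\Psi^0$ be self-adjoint with principal symbol
$$\vartheta(x,\xi)=\int_0^{T_0}\Big(1-\frac{\tau}{T_0}\Big)\chi\Big(x+\tau\frac{\xi}{|\xi|}\Big)d\tau.$$
The principal symbol of $i[G_0,\Theta]$ is $\frac{\xi}{|\xi|}\cdot\nabla_x\vartheta=\overline\chi-\chi$. We apply the sharp G\aa rding inequality to $\overline\chi-c_0$ and to $\chi(\sup|\vartheta|\pm\vartheta)$. This gives
\begin{align*}
c_0\|w\|^2&\leq(i[G_0,\Theta]w,w)+\|\sqrt\chi\,w\|^2+C\|w\|_{H^{-1/2}}^2,\\
|\re(\chi w,\Theta w)|&\lesssim\|\sqrt\chi\,w\|^2+\|w\|_{H^{-1/2}}^2.
\end{align*}
Since $|(i[G_0,\Theta]w,w)|=2|\im(f-i\lambda\chi w,\Theta w)|$, we deduce from \eqref{imag} that
$$\|w\|^2\lesssim\|f\|\|w\|+|\lambda|\,\|w\|_{H^{-1/2}}^2.$$
The part of $w$ where $G_0>\lambda^2/2$ has $H^{-1/2}$ norm $O(|\lambda|^{-1}\|w\|)$. The remaining part has $L^2$ norm at most $2\lambda^{-2}\|f-i\lambda\chi w\|$. Hence $\|w\|_{H^{-1/2}}\lesssim|\lambda|^{-1}(\|w\|+\|f\|)$, and so $\|w\|\lesssim\|f\|$.

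\medskip
\emph{\textbf{Case 2}: general $\chi$.} We argue as in \cite{AL}. Define $k\sim\lambda^2$ by $k\tanh(bk)=\lambda^2$, so that $\|(|D|-k)w\|\lesssim\|(G_0-\lambda^2)w\|$. Let $w_1$ be the part of $w$ with $||\xi|-k|\leq1$. Since
$$\|e^{it\Delta}w_1-e^{-itk^2}w_1\|\leq t\|(\Delta+k^2)w_1\|,$$
Proposition \ref{Jaf} gives $\|w_1\|\lesssim k\|(|D|-k)w\|+\|\sqrt\chi\,w_1\|$. Also $\|w-w_1\|\leq\|(|D|-k)w\|$. Therefore
$$\|w\|\lesssim\lambda^2\|f-i\lambda\chi w\|+\|\sqrt\chi\,w\|\lesssim\lambda^2\|f\|+|\lambda|^{5/2}\|f\|^{1/2}\|w\|^{1/2},$$
where we used \eqref{imag}. Thus $\|w\|\lesssim|\lambda|^5\|f\|$.
\end{proof}

\section{Stabilization of the nonlinear equation}

Until Section \ref{secflux}, the pressure is $P=\chi\psi$. The main step is an energy inequality which contains no linear error term. We may decrease $\delta_0$, independently of $N$.

\begin{proposition}\label{energy}
If $u$ is a smooth solution on $[0,T]$ with $|u|_m\leq\delta_0$, then
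$$\E_N(u(t))\leq C\E_N(u(0))\exp\Big(C\int_0^t|u(t')|_m\,dt'\Big),$$
where $C$ does not depend on $T$.
\end{proposition}

\subsection{Reduction to a linear system}

For $z=(\zeta,U)$, define
$$a=1+\partial_tB+V\cdot\nabla B+\chi B,\qquad M'z=\big((G-G_0)U,\,(1-a)\zeta\big),\qquad M=M'-V\cdot\nabla.$$
The equation gives $|\partial_tu|_{m-2}+|\partial_t^2u|_{m-4}\lesssim|u|_m$. Consequently,
\begin{equation}\label{coef}
\|(B,V,a-1)\|_{H^{d+5}}+\|\partial_ta\|_{L^\infty}+\|\partial_t\eta\|_{H^r}\lesssim|u|_m,
\end{equation}
and
\begin{equation}\label{Mprime}
\|M'z\|_\sigma\lesssim|u|_m\|z\|_{\sigma+1/2},\qquad\sigma\in\{-\tfrac12,0\}.
\end{equation}
Following \cite[Chapter 4]{Lbook}, we use Alinhac's good unknowns
$$z_j=\partial_j^Nu-b_j,\qquad b_j=(0,B\partial_j^N\eta),\qquad1\leq j\leq d.$$

\begin{lemma}\label{quasi}
We have
\begin{equation}\label{zj}
\partial_tz_j=(A+M)z_j+[\partial_j^N,A]u+R_j,\qquad\|R_j\|_0\lesssim|u|_m\E_N(u).
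\end{equation}
\end{lemma}

\begin{proof}
Write $\partial=\partial_j$ and $z_j=(\zeta,U)$. Let $(S_1,S_2)$ be the sum in \eqref{Faa} for $n=N$. By \eqref{dF},
\begin{align*}
\partial_t\zeta&=GU-V\cdot\nabla\zeta-\zeta\dv V+S_1,\\
\partial_tU&=-V\cdot\nabla U-a\zeta-\chi U-[\partial^N,\chi]\psi+S_2-BS_1.
\end{align*}
Thus $R_j=(S_1-\zeta\dv V,\ S_2-BS_1)$. Lemma \ref{tame} bounds $S_1$ in $L^2$, and it bounds in $H^1$ all the terms with $l_1\leq N-2$.

The only other term is a multiple of $d^2F(u)[v,\partial u]$, where $v=(\zeta',\varphi')=\partial^{N-1}u$. We differentiate the second identity of \eqref{dF} with respect to $u$ in the direction $\partial u$. The terms $\partial B\,V\cdot\nabla\zeta'$ cancel, and we get
$$(d^2F_2-B\,d^2F_1)[v,\partial u]=\partial B\,\big(G(\varphi'-B\zeta')-\zeta'\dv V\big)-\partial V\cdot(\nabla\varphi'-B\nabla\zeta').$$
By the definition of $\E_N$,
$$\|\nabla\varphi'-B\nabla\zeta'\|_{H^{1/2}}+\|\varphi'-B\zeta'\|_{H^{3/2}}\lesssim\E_N(u).$$
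So this expression is $O(|u|_m\E_N(u))$ in $H^{1/2}$.
\end{proof}

\subsection{Energy inequality}

We perturb the form $e$ of Section 3 into
$$E=e+e_1,\qquad e_1(z,z)=((a-1)\zeta,\zeta)+((G-G_0)U,U).$$
For $\delta_0$ small, $E(z,z)\sim\|z\|_0^2$ on $X_0^0$.

\begin{lemma}\label{basic}
If $z\in C^1([0,T];X_0^2)$ is real and $\partial_tz=(A+M)z+f$, then
$$\frac{d}{dt}E(z,z)\leq C|u|_m\|z\|_0^2+2E(f,z).$$
\end{lemma}

\begin{proof}
Call a term admissible if it is $O(|u|_m\|z\|_0^2)$. The terms containing $\partial_ta$ and $\partial_tG$ are admissible by \eqref{coef} and Lemma \ref{DN}. Write $e=e_0+e'$, where
$$e_0(z,z)=\|\zeta\|_{L^2}^2+(G_0U,U),\qquad e'(z,z)=2(\zeta,\chi U)+\|\chi U\|_{L^2}^2.$$
The transport term is
\begin{align*}
E(V\cdot\nabla z,z)={}&(GU,V\cdot\nabla U)\\
&-\int\Big(\tfrac12\dv(aV)\zeta^2+\dv(\chi V)\zeta U+\tfrac12\dv(\chi^2V)U^2\Big),
\end{align*}
which is admissible by \eqref{Rel}. Next,
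$$(e_0+e_1)\big((A_0+M')z,z\big)=(aGU,\zeta)-(a\zeta,GU)=0.$$
Therefore
$$E\big((A+M')z,z\big)=e(Az,z)+e'(M'z,z)+e_1\big((A-A_0)z,z\big).$$
The first term is non-positive by \eqref{diss}. The second is admissible by \eqref{Mprime} and the bound $|e'(w,z)|\lesssim\|w\|_{-1/2}\|z\|_0$. The third is admissible because $A-A_0$ is bounded on $X^0$.
\end{proof}

The commutator in \eqref{zj} is linear in $u$, so Lemma \ref{basic} applied to $z_j$ does not give Proposition \ref{energy}. We first reassemble the $z_j$. Let $\Lambda_j\in\Psi^{-N}$ be the multiplier with symbol $(-i\xi_j)^N/\sum_l\xi_l^{2N}$, set to $0$ at $\xi=0$. Then $\sum_j\Lambda_j\partial_j^N=I-\Pi$. Define
\begin{equation}\label{usharp}
u^\sharp=\Pi u+\sum_j\Lambda_jz_j=u-\sum_j\Lambda_jb_j=(\eta,\psi^\sharp).
\end{equation}
For $|\alpha|=N$ we have
$$\partial^\alpha\psi-B\partial^\alpha\eta=\partial^\alpha\psi^\sharp+\sum_j[\partial^\alpha\Lambda_j,B]\partial_j^N\eta.$$
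Together with \eqref{comm} and \eqref{usharp}, this shows that
\begin{equation}\label{equiv}
\E_N(u)\sim\|u^\sharp\|_N\sim|u|_0+\sum_j\|z_j\|_0,\qquad\|u-u^\sharp\|_{N-1/2}\lesssim|u|_m|u|_N.
\end{equation}

\begin{proof}[Proof of Proposition \ref{energy}]
Let $W=A^{2N}u^\sharp$. Its first component has zero mean, and $\|W\|_0\sim\E_N(u)$ by \eqref{iso} and \eqref{equiv}. By Lemma \ref{basic} and Gronwall's inequality, it suffices to prove that
\begin{equation}\label{Weq}
\|\partial_tW-(A+M)W\|_0\lesssim|u|_m\E_N(u).
\end{equation}

Say that a $2\times2$ matrix of operators has order $p$ if its diagonal entries are in $\Psi^p$, its upper right entry is in $\Psi^{p+1/2}$, and its lower left entry is in $\Psi^{p-1/2}$. It then maps $X^{s+p}$ to $X^s$, and orders add under composition. The matrix $A_0$ has order $\frac12$, the matrix $A-A_0$ has order $0$, and $A_0^2=-G_0I$. Hence
$$Y_j:=A^{2N}\Lambda_j=q_j(D)I+Y_j',$$
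where $q_j(D)\in\Psi^0$ is a scalar multiplier and $Y_j'$ has order $-\frac12$.

Since $Az_j+[\partial_j^N,A]u=\partial_j^NAu-Ab_j$, equations \eqref{zj} and \eqref{usharp} give
$$\partial_tu^\sharp=Au^\sharp+\Pi(F(u)-A_0u)+\sum_j\big([A,\Lambda_j]b_j+\Lambda_jMz_j+\Lambda_jR_j\big).$$
Applying $A^{2N}$, we find
\begin{align*}
\partial_tW-(A+M)W={}&A^{2N}\Pi(F(u)-A_0u)-MA^{2N}\Pi u\\
&+\sum_j\big(A^{2N}[A,\Lambda_j]b_j+[Y_j,M]z_j+Y_jR_j\big).
\end{align*}
The two terms containing $\Pi$ are $O(|u|_m^2)$ in $X^0$. The matrix $A^{2N}[A,\Lambda_j]=A^{2N}[A-A_0,\Lambda_j]$ has order $-1$, and $\|b_j\|_{-1/2}\lesssim|u|_m|u|_N$. The term $Y_jR_j$ is bounded by Lemma \ref{quasi}.

It remains to check that $[Y_j,M]$ has norm $O(|u|_m)$ on $X^0$. For $[Y_j,V\cdot\nabla]=[Y_j,V]\cdot\nabla+V\cdot[Y_j,\nabla]$, this follows from \eqref{comm} and \eqref{coef}. For $[q_j(D),M']$, it follows from \eqref{comm} and \eqref{DNcomm}. The products $Y_j'M'$ and $M'Y_j'$ are bounded separately, by \eqref{Mprime}. This proves \eqref{Weq}.
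\end{proof}

\subsection{Local existence and uniqueness}

\begin{lemma}\label{local}
There exists $\varepsilon_1>0$ such that every smooth $u_0$ with $\int\eta_0=0$ and $\E_N(u_0)\leq\varepsilon_1$ gives rise to a smooth solution on $[0,1]$ with $|u|_m\leq\delta_0/2$. Moreover, a solution with $|u|_m<\delta_0$ is the only solution with its initial value.
\end{lemma}

\begin{proof}
Add $\nu\Delta u$, with $0<\nu\leq1$, to the right side of the equation. By Lemma \ref{tame}, applied with $N$ and with all larger integers, this semilinear parabolic system has a smooth solution as long as $|u|_m<\delta_0$.

Replace $a$ by $a-\nu\Delta B$. Then \eqref{coef} and Lemma \ref{basic} hold uniformly in $\nu$. Equation \eqref{zj} for $z_j=(\zeta,U)$ acquires the term $\nu h$, where $h=\Delta z_j+(0,2\nabla B\cdot\nabla\zeta)$. We integrate by parts, use $[\partial_l,G]=dG(\eta)[\partial_l\eta]$, and interpolate. This gives
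$$E(h,z_j)\leq-c\|z_j\|_1^2+C\|z_j\|_{1/2}\|z_j\|_1\leq C'\|z_j\|_0^2.$$
Also $\|[\partial_j^N,A]u\|_0\lesssim|u|_N$. We apply Gronwall's inequality to $|u|_0^2+\sum_jE(z_j,z_j)$ and use \eqref{equiv}. It follows that $\E_N(u(t))\leq C\E_N(u_0)$ for $t\leq1$, uniformly in $\nu$.

For $\varepsilon_1$ small, this keeps $|u|_m\leq\delta_0/2$ on $[0,1]$. The same estimate then holds with any larger integer in place of $N$. By compactness, a subsequence converges to a smooth solution as $\nu\to0$.

For uniqueness, let $u+v$ be a second solution, with $v=(\zeta,\varphi)$ vanishing at some time. Near that time $|u+v|_m<\delta_0$, by continuity. By \eqref{dF} and Taylor's formula, $z=(\zeta,\varphi-B\zeta)$ solves $\partial_tz=(A+M)z+f$ with
$$\|f\|_0\lesssim|v|_0+|v|_r^2\lesssim|v|_0(1+|v|_{m})\lesssim\|z\|_0.$$
Lemma \ref{basic} shows that $v$ continues to vanish.
\end{proof}

\subsection{Global existence and decay}

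\begin{proof}[Proof of Theorem \ref{main}]
First let $u_0$ be smooth. Put $\varepsilon=\E_N(u_0)$ and $\kappa=\gamma(N-m-\frac32)$. Since $\gamma\geq\frac13$ and $N\geq2m+6$,
\begin{equation}\label{kappa}
\kappa>1,\qquad\kappa\geq\gamma/2,\qquad2\kappa-1\geq\gamma N.
\end{equation}
Let $Z(T)=\sup_{t\leq T}\langle t\rangle^\kappa|u(t)|_m$. As long as $Z\leq\delta_0$, Proposition \ref{energy} gives $\E_N(u(t))\leq C\varepsilon$.

The first component of $F(u)-A_0u$ has zero mean. We use Duhamel's formula, Theorem \ref{thmlin} with $(\sigma,s)=(m,N-\frac32)$, and \eqref{quad}:
$$|u(t)|_m\lesssim\varepsilon\langle t\rangle^{-\kappa}+\varepsilon Z(t)\int_0^t\langle t-t'\rangle^{-\kappa}\langle t'\rangle^{-\kappa}dt'\lesssim\varepsilon\langle t\rangle^{-\kappa}.$$
For $\varepsilon_0$ small, we obtain $Z\leq\delta_0/2$ and $\E_N(u(t))\leq\varepsilon_1$. By continuity and Lemma \ref{local}, the solution is global and these bounds hold for all $t$.

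To reach the exponent $\gamma N$, we restart at time $t/2$:
$$u(t)=e^{tA/2}u^\sharp(t/2)+e^{tA/2}(u-u^\sharp)(t/2)+\int_{t/2}^te^{(t-t')A}\big(F(u)-A_0u\big)(t')\,dt'.$$
By Theorem \ref{thmlin}, \eqref{equiv} and the second bound in \eqref{quad},
$$\|u(t)\|_0\lesssim\varepsilon\langle t\rangle^{-\gamma N}+\varepsilon^2\langle t\rangle^{-\gamma(N-1/2)-\kappa}+\varepsilon^2\langle t\rangle^{1-2\kappa}.$$
In view of \eqref{kappa}, this proves \eqref{mainest}.

For general $u_0$, let $S_n$ be a smooth cut-off to frequencies $|\xi|\lesssim n$. Let $B$ and $B_n$ correspond to $u_0$ and $S_nu_0$. For $|\alpha|=N$,
\begin{align*}
\partial^\alpha S_n\psi_0-B_n\partial^\alpha S_n\eta_0={}&S_n(\partial^\alpha\psi_0-B\partial^\alpha\eta_0)\\
&+[S_n,B]\partial^\alpha\eta_0+(B-B_n)S_n\partial^\alpha\eta_0.
\end{align*}
Since $\|B-B_n\|_{C^1}\lesssim n^{-1}$, this identity and \eqref{comm} give $\E_N(S_nu_0)\lesssim\E_N(u_0)$. A subsequence of the corresponding smooth solutions converges in $H^{N-1}$, locally uniformly in time. The limit is a solution, and it satisfies \eqref{mainest} by weak lower semicontinuity. It is unique by Lemma \ref{local}.
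\end{proof}

\subsection{The flux feedback}\label{secflux}

\begin{proof}[Proof of Theorem \ref{flux}]
Now $P=\mathcal D\psi+\mathcal K(G-G_0)\psi$, where $\mathcal D=\mathcal KG_0+\Pi\in\Psi^{-1}$. In $A$ and $L(\lambda)$ we replace $\chi$ by $\mathcal D$, and we take $e=e_0+e'$ with $e'(z,z)=\|\Pi U\|_{L^2}^2$. Then $A:X_0^{s+1/2}\to X_0^s$ is still an isomorphism, and on $X_0^{1/2}$,
$$\re e(Az,z)=-\|\sqrt\chi\,\partial_x^{-1}G_0U\|_{L^2}^2-\|\Pi U\|_{L^2}^2\leq0.$$

We prove Proposition \ref{stat} with $\gamma=1$, again omitting the index of $L^2$ norms. The mean value decouples in $L(\lambda)w=f$, so we may assume $\Pi w=0$. The operator $H=\partial_x^{-1}G_0$ is an isomorphism of the mean-zero functions in $L^2$. The function $v=Hw$ satisfies
$$(G_0-\lambda^2)v+i\lambda\Gamma(\chi v)=Hf,\qquad\Gamma=-\partial_x^{-2}G_0.$$
Pair this with $\Gamma^{-1}v$ and take the imaginary part. We get $|\lambda|\|\sqrt\chi\,v\|^2\lesssim\|f\|\|G_0v\|$, and injectivity follows as before. For large $\lambda$ the equation gives $\|G_0v\|\lesssim\lambda^2\|v\|+\|f\|$, so
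$$\|\sqrt\chi\,v\|^2\lesssim|\lambda|\|f\|\|v\|+\|f\|^2.$$

Let $v_1\in\mathrm{span}(e^{\pm inx})$ be the component of $v$ for the eigenvalue of $G_0$ nearest to $\lambda^2$. Since $\sup_{n\geq1}|\widehat\chi(2n)|<\widehat\chi(0)$, we have $\|v_1\|\lesssim\|\sqrt\chi\,v_1\|$. The eigenvalues are uniformly separated. Hence, on the other modes, $(G_0-\lambda^2)^{-1}$ is uniformly bounded. So is $\lambda\Gamma(G_0-\lambda^2)^{-1}$, as one sees by treating $|\xi|\leq\lambda^2/2$ and $|\xi|>\lambda^2/2$ separately. It follows that $\|v\|\lesssim\|f\|+\|\sqrt\chi\,v\|$, and therefore $\|v\|\lesssim|\lambda|\|f\|$. The reduction in Section 3.1 now gives Theorem \ref{thmlin} with $\gamma=1$.

For the nonlinear estimates, we drop the term $\chi B$ from $a$. The second component of $R_j$ acquires the terms
$$-\mathcal D(B\partial_x^N\eta)-\partial_x^N\mathcal K(G-G_0)\psi.$$
They are $O(|u|_m|u|_N)$ in $H^1$, by \eqref{quad} and because $\mathcal K\in\Psi^{-2}$. For the same reason, the quadratic part of $P$ satisfies \eqref{quad}, and we add it to $F(u)-A_0u$ in the equation for $u^\sharp$ and in Duhamel's formula. In the uniqueness proof, the new linear term $\mathcal K((G-G_0)U-\dv(V\zeta))$ is $O(\|z\|_0)$ in $H^1$.

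Finally, $A-A_0$ has order $0$, we have $|e'(w,z)|\lesssim\|w\|_{-1/2}\|z\|_0$, and $e'(V\cdot\nabla z,z)$ is admissible. So the proofs of Lemma \ref{basic}, Proposition \ref{energy}, Lemma \ref{local} and Theorem \ref{main} apply.
\end{proof}

\section{Obstructions to stabilization}

\subsection{Slow wave packets}

\begin{proof}[Proof of Theorem \ref{sharp}]
Take $u_0=\varepsilon z$, with $z\in X_0^N$ smooth and real. By Duhamel's formula, $u(t)=\varepsilon e^{tA}z+O(\varepsilon^2)$ in $X^0$. Letting $\varepsilon\to0$, we obtain
\begin{equation}\label{linf}
\|e^{tA}z\|_0\lesssim f(t)\|z\|_N.
\end{equation}
This extends to complex $z$ by linearity.

Choose a smooth $\theta\neq0$ with $\chi\theta=0$, and $k=n\xi_0$ with $\xi_0\in\Z^d\setminus\{0\}$. Set
$$\varphi=\theta e^{ik\cdot x},\qquad\lambda^2=|k|\tanh(b|k|),\qquad z=(-i\lambda^{-1}G_0\varphi,\ \varphi).$$
For large $n$ we have $\|z\|_0\sim n^{1/2}$ and $\|z\|_N\lesssim n^{N+1/2}$. Moreover,
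$$(A-i\lambda)z=\big(0,\ i\lambda^{-1}(G_0-\lambda^2)\varphi\big).$$
At the frequency $k+\xi$, the symbol of $G_0-\lambda^2$ is $O(||k+\xi|-|k||)=O(|\xi|)$. Hence $\|(A-i\lambda)z\|_0\lesssim n^{-p}\|z\|_0$ with $p=\frac12$.

Suppose now that a closed geodesic of direction $\xi_0$ avoids $\supp\chi$. Then we can choose $\theta$ with $\xi_0\cdot\nabla\theta=0$. On the spectrum of $\theta$ we have $0\leq|k+\xi|-|k|\leq|\xi|^2/|k|$, so the same bound holds with $p=\frac32$.

Since the semigroup is bounded, $\|e^{tA}z-e^{i\lambda t}z\|_0\lesssim tn^{-p}\|z\|_0$. Choose $n\sim\langle t\rangle^{1/p}$ so large that $\|e^{tA}z\|_0\geq\frac12\|z\|_0$. Then \eqref{linf} gives $f(t)\gtrsim\langle t\rangle^{-N/p}$.
\end{proof}

\subsection{Ill-posedness for the third feedback}

Where $\chi V\neq0$, the law \eqref{law3} creates a mode whose growth rate is proportional to the frequency. We test the equation against this mode, in the spirit of the Lax--Mizohata theorem and its nonlinear versions (see \cite{Met}).

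\begin{proof}[Proof of Theorem \ref{ill}]
Let
$$\psi_0=\varepsilon'\sum_{j\geq1}2^{-j(N+3/4)}\cos(2^jx_1).$$
It is as small as we wish in $H^{N+1/2}$. If $\theta\geq0$ is smooth and not identically zero, then $\widehat\theta$ decays rapidly, and so
\begin{equation}\label{lac}
\Big|\int\theta\,\partial_1^N\psi_0\,e^{-inx_1}dx\Big|\geq c\,n^{-3/4},\qquad n=2^j\text{ large}.
\end{equation}
In particular $V_1:=\partial_1\psi_0$ does not vanish on any open set. We fix $\theta$ with support in $\{\chi V_1\neq0\}$.

Suppose that $u$ is a solution on $[0,T]$, that is, $\partial_tu=F(u)-(0,\chi F_1(u))$. In this proof the constants may depend on $u$. After decreasing $T$, we have $T\leq1$ and $|u|_m\leq\delta_0$. Formula \eqref{Faa} with $N$ derivatives holds in $H^{-1}$, by density. By Lemma \ref{tame}, the function $v=\partial_1^Nu\in L^\infty_tL^2_x$ satisfies
$$\partial_tv=dF(u)v-(0,\chi\,dF_1(u)v)+O_{L^2}(1).$$
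Since $u$ is Lipschitz in time with values in $H^r$, we have $dF(u(t))-dF(u(0))=O(t)$ in $\mathcal L(L^2,H^{-1})$.

At $t=0$ we have $G=G_0$, $V=\nabla\psi_0$ and $B=G_0\psi_0$. Set $z=(\zeta,U)=(v_1,\ v_2-(G_0\psi_0)v_1)$. By \eqref{dF},
\begin{equation}\label{frozen}
\begin{split}
\partial_t\zeta&=G_0U-\nabla\psi_0\cdot\nabla\zeta+R_1,\\
\partial_tU&=-\nabla\psi_0\cdot\nabla U-\chi(G_0U-\nabla\psi_0\cdot\nabla\zeta)+R_2,
\end{split}
\end{equation}
where $R_1,R_2=O_{L^2}(1)+O_{H^{-1}}(t)$. At the frequency $(n,0,\dots,0)$, the principal symbol of this system is $n\mathbf M(x)$, with
$$\mathbf M=\begin{pmatrix}-iV_1&1\\ i\chi V_1&-iV_1-\chi\end{pmatrix}.$$
Near $\supp\theta$, using the principal square root, define the $C^2$ functions
$$\beta=\tfrac12\big(-\chi+\sqrt{\chi^2+4i\chi V_1}\big),\qquad\mu=\beta-iV_1,\qquad\ell=(\beta+\chi,\ 1).$$
Since $\beta^2+\chi\beta=i\chi V_1$, we have $\ell\mathbf M=\mu\ell$. Since $(\re\sqrt w)^2=\frac12(|w|+\re w)$ and $\chi V_1\neq0$, we also have $\re\mu\geq c>0$ on $\supp\theta$.

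Let $w_n=\theta e^{-nt\mu}\ell$, so that $\|w_n\|_{H^1}\lesssim(1+nt)e^{-cnt}$, and let
$$I_n(t)=\int w_n\cdot z\;e^{-inx_1}dx.$$
For any $w\in H^1$,
$$\|(G_0-n)(we^{-inx_1})\|_{L^2}\lesssim\|w\|_{H^1}.$$
We differentiate $I_n$, use \eqref{frozen}, and move $G_0$ and $\nabla$ onto the test function. The terms of size $n$ cancel, because $\partial_tw_n+nw_n\mathbf M=0$. We are left with
$$|I_n'(t)|\lesssim\|w_n\|_{H^1}+t\|w_ne^{-inx_1}\|_{H^1}\lesssim(1+nt)e^{-cnt}.$$
Since $I_n(T)=O(e^{-cnT})$, it follows that $I_n(0)=O(1/n)$. But $z(0)=(0,\partial_1^N\psi_0)$, so $I_n(0)$ is the integral in \eqref{lac}. This is a contradiction.
\end{proof}

\end{document}
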